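\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Exa}{Example}
\newtheorem{Rem}{Remark}
\newtheorem*{Def*}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\av}[1]{\left\|#1\right\|}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathcal{Z}}

\title{Universality classes of the gradient catastrophe for conservation laws with nonlocal dispersion and dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We describe the first gradient catastrophe of a scalar conservation law perturbed by a small Fourier multiplier, whose symbol behaves like $(\kappa+i\theta\,\mathrm{sgn}\,\xi)|\xi|^\beta$ on long waves. For every $\beta>2/3$ we prove that: i) the associated model equation has, up to symmetries, exactly one solution emerging from the cubic root profile, ii) the rescaled solution converges to it on its whole life-span, for every nonlinearity and every generic initial datum. The life-span is infinite if $\beta\geq2$, and in a larger range in the presence of dissipation. This establishes, for constant coefficient perturbations, the universality classes conjectured by Masoero, Raimondo and Antunes. The critical window is centred at the unperturbed catastrophe if $\beta>5/3$, but in general it is not if $4/3<\beta<5/3$.
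\end{abstract}

\section*{Introduction}

The subject of this paper is the Cauchy problem
\begin{equation}\tag{G}\label{G}
u_t+a(u)u_x+M(D)u=0,\qquad u(x,0)=\varphi(x),\qquad x\in\R,
\end{equation}
where $a$ is smooth, $\varphi\in H^\infty$, and $M(D)$ is a small Fourier multiplier with $\mathrm{Re}\,M\geq0$. The typical case is $M(\xi)=\e^{-1}n(\e\xi)$, where $n(\xi)$ is asymptotic, as $\xi\to0$, to
\[
m(\xi)=(\kappa+i\theta\,\mathrm{sgn}\,\xi)\,|\xi|^\beta .
\]
The class contains the Burgers ($\beta=2$, $\theta=0$), KdV ($\beta=3$, $\kappa=0$) and Benjamin--Ono ($\beta=2$, $\kappa=0$) equations. It also contains their fractional versions and all mixtures of fractional dispersion and dissipation.

When $M$ is dropped, \eqref{G} reduces to the Hopf equation
\begin{equation}\tag{H}\label{H}
u_t+a(u)u_x=0,\qquad u(x,0)=\varphi(x),
\end{equation}
whose solution generically develops a cubic root singularity at a point $(x_c,t_c)$. Dubrovin \cite{Du} conjectured that, for local Hamiltonian perturbations, the solution near this point has a universal shape. Masoero, Raimondo and Antunes \cite{MRA} extended the conjecture to nonlocal equations. They predicted that the solution, observed with amplitude $\la$ in a window of width $\la^3$ and duration $\la^2$, converges to a special solution of the model equation
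\begin{equation}\tag{U}\label{U}
U_T+UU_X+m(D)U=0 ,
\end{equation}
so that each symbol $m$ defines a universality class.\\

The rigorous results known to us come from two methods. The first is integrability. Claeys and Grava treated KdV and its hierarchy for a class of analytic data \cite{CG1,CG2}. Blackstone, Miller and Mitchell treated the Benjamin--Ono equation for rational data \cite{BMM}; see also \cite{GGM}. The second method is the matching of asymptotic expansions for viscous equations. It goes back to Il'in \cite{Il} and was developed in \cite{ChG,ACG,WYZ}.

Both methods start from an explicit candidate for the limit: a Painlev\'e transcendent or a Pearcey-type integral. For a general symbol $m$ there is no such candidate. We know of no earlier proof, for a non-integer $\beta$, that the special solution exists, and of no result for a non-integrable equation in the Benjamin--Ono class.\\

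We start instead from the idea used by Masoero and Raimondo \cite{MR} on intervals $[0,t_0]$ with $t_0<t_c$. In Kato's theory of quasilinear equations \cite{Ka} the operator $M(D)$ drops out of all Sobolev estimates, so that all perturbations can be handled at once. We observe that it also drops out after every change of scale. The estimates can therefore be carried through all the scales which separate the initial datum from the critical window. Our results are as follows.
\begin{itemize}
\item For $\beta>2/3$, equation \eqref{U} has exactly one solution $U$, up to translations and Galilean transformations, which approaches the cubic root profile as $T\to-\infty$ (Theorems \ref{thm:unique} and \ref{thm:main}).
\item For every $a$ and every generic $\varphi$, the solution of \eqref{G}, rescaled about a point which tends to the catastrophe, converges to $U$ as long as $U$ exists (Theorem \ref{thm:main}).
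\item $U$ exists for all $T$ if $\beta\geq2$, if $\kappa>0$ and $\beta>3/2$, or if $\theta=0$ and $\beta>1$ (Theorem \ref{thm:global}).
\item If $\beta>5/3$, the window can be centred at $(x_c,t_c)$. If $4/3<\beta<5/3$ this is false in general: the centre moves by much more than the width of the window (Theorem \ref{thm:centre}).
\end{itemize}
We do not treat the nonlinear perturbations also envisaged in \cite{MRA}, nor the string equations proposed there, and we give no rate of convergence.

Several tools come from other problems. Modulated self-similar variables and weighted transport estimates around the cubic root profile were used to construct shocks in \cite{CGM,BSV}. Oh and Pasqualotto \cite{OP} combined them with high order energy estimates for equations of type \eqref{G}, in a regime where the perturbation remains negligible up to the singularity. For the cubic root profile that regime is $\beta<2/3$, complementary to ours. The scheme of compactness followed by a Liouville theorem is that of Martel and Merle \cite{MM}. The cubic correction to the energy in Section \ref{sec:global} is of the kind used in \cite{CKSTT}.\\

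Sections \ref{sec:mult} and \ref{sec:kato} collect what we need on Fourier multipliers, on Kato's theory and on the Hopf equation. In Section \ref{sec:uniform} we prove the uniform estimates, and in Section \ref{sec:critical} the uniqueness of the special solution. Section \ref{sec:univ} contains the universality theorem. The last two sections deal with the life-span of $U$ and with the position of the window.

\subsection*{Notation}
Solutions are real valued. We write $\av{\cdot}$ and $(\cdot,\cdot)$ for the norm and the scalar product of $L^2(\R)$, and $\av{\cdot}_\infty$ for the supremum norm. We put $H^\infty=\bigcap_kH^k$, $\br x=(1+x^2)^{1/2}$ and $D=-i\pa_x$. The relation $A\lesssim B$ means $A\leq CB$, with $C$ independent of the small parameter and of time. We often use Moser's inequality
\begin{equation}\label{moser}
\av{\pa^{k_1}f\cdots\pa^{k_l}f}\lesssim\av f_\infty^{l-1}\av{\pa^{k_1+\dots+k_l}f}.
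\end{equation}

\section{Fourier multipliers}\label{sec:mult}

Fix $\beta>2/3$, $\kappa\geq0$ and $\theta\in\R$, with $(\kappa,\theta)\neq(0,0)$. We label the perturbations by the amplitude $\la\in(0,1]$ of the critical window, and write
\[
M=M_\la,\qquad M_\la(\xi)=\la^{-2}m_\la(\la^3\xi).
\]
Our assumptions are:
\begin{itemize}
\item[(M1)] $m_\la$ is continuous, $m_\la(-\xi)=\overline{m_\la(\xi)}$ and $\mathrm{Re}\,m_\la\geq0$.
\item[(M2)] $m_\la\to m$ locally uniformly as $\la\to0$.
\item[(M3)] $|m_\la(\xi)|\lesssim|\xi|^{\beta_1}+|\xi|^{\beta_2}$, for some $2/3<\beta_1\leq\beta\leq\beta_2$.
\end{itemize}
We put $\gamma=\frac32\beta_1-1>0$.

\begin{Exa}\label{ex:hom}
If $M=\e\,m$, take $\la=\e^{1/(3\beta-2)}$. Then $m_\la=m$ and $\beta_1=\beta$.
\end{Exa}

\begin{Exa}\label{ex:long}
Let $M(\xi)=\e^{-1}n(\e\xi)$, where $n$ satisfies (M1), grows at most polynomially, and $n/m\to1$ as $\xi\to0$, with $\beta>1$. Take $\la=\e^{(\beta-1)/(3\beta-2)}$. Then $m_\la(\xi)=\rho^{-\beta}n(\rho\xi)$ with $\rho=\e^{1/(3\beta-2)}$, and the assumptions hold with $\beta_1=\beta$. For instance, the Benjamin equation, $n=i\xi|\xi|-i\xi^3$, has the same $m$ as the Benjamin--Ono equation.
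\end{Exa}

The solutions of \eqref{U} that we need are unbounded. Let $\Z$ be the space of smooth functions $f$ with $f_x\in H^\infty$. They satisfy $|f(x)-f(0)|\leq|x|^{1/2}\av{f_x}$. If $|n(\xi)|\leq|\xi|^{\beta_1}+|\xi|^{\beta_2}$, we define $n(D)f$ as the inverse Fourier transform of $n(\xi)(i\xi)^{-1}\widehat{f_x}$. Since $\beta_1>1/2$, the Cauchy--Schwarz inequality gives, for each $j$ and a suitable $k$,
\begin{equation}\label{mult}
\av{n(D)f}_{W^{j,\infty}}\lesssim\av{f_x}_{H^k}.
\end{equation}

\begin{Lem}\label{lem:kernel}
Let $R\geq1$ and $\omega(x)=\br{x/R}^{-7/6}$. There is a $k$ such that, for $f\in\Z$ and uniformly in $R$,
\begin{align}
\av{\br x^{-1/2}m(D)f}_\infty&\lesssim\max_{j\leq k}\av{\br x^{-1/2}\pa^jf}_\infty,\label{k1}\\
\av{[m(D),\omega]f}&\lesssim R^{-1/2}\av{\omega f}+R^{-1}\av{f_x}_{H^k}.\label{k2}
\end{align}
\end{Lem}
\begin{proof}
Use a smooth cut-off to write $m=m_0+m_1$, where $m_0$ has compact support and $m_1$ vanishes near $0$. The operator $m_0(D)$ is the convolution with a kernel $\mathcal K=O(\br x^{-1-\beta})$. For large $N$, the operator $m_1(D)$ is $(1-\pa^2)^N$ followed by the convolution with a bounded, rapidly decreasing kernel. Since $\beta>1/2$, this gives \eqref{k1}.

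The commutator $[m_0(D),\omega]$ acts on $\omega f$ with the kernel
\[
\mathcal K(x-x')\bigl(1-\omega(x)/\omega(x')\bigr).
\]
Where $|x'|\leq2|x|+R$, this kernel is $O\bigl(\br{x-x'}^{-1-\beta}|(x-x')/R|^{2/3}\bigr)$. By Young's inequality this region contributes an operator of norm $O(R^{-2/3})$. In the remaining region the kernel is $O\bigl(\omega(x)|x'|^{-1-\beta}|x'/R|^{7/6}\bigr)$, and its Hilbert--Schmidt norm is $O(R^{-\beta})$. Both bounds use $\beta>2/3$.

Finally, $m_1=i\xi\,n_1$, where $n_1$ is smooth and $n_1'$ grows at most polynomially. Hence
\[
[m_1(D),\omega]f=[n_1(D),\omega]f_x+n_1(D)(\omega'f).
\]
The first term is $O(R^{-1}\av{f_x}_{H^k})$, because $\int|\eta|\br\eta^k|\hat\omega(\eta)|\,d\eta\lesssim R^{-1}$. For the second, use $|\omega^{(j)}|\lesssim R^{-1}\omega$ for $j\geq1$.
\end{proof}

\section{Kato's theory and the Hopf equation}\label{sec:kato}

Put $v_0=a(\varphi)$. We assume that the catastrophe is \emph{generic}: $v_0'$ attains a negative minimum at a single point $z_c$, and $v_0'''(z_c)>0$. The solution $u^0$ of \eqref{H} then breaks at
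\[
t_c=-1/v_0'(z_c),\qquad x_c=z_c+t_cv_c,\qquad\text{where }\ u_c=\varphi(z_c),\quad v_c=a(u_c).
\]
Let $\sigma=t_c^4v_0'''(z_c)/6$. Replacing $x$ by $\sigma^{1/2}x$, which multiplies $m$ by $\sigma^{\beta/2}$, and then multiplying $u$ by a constant, we arrange that
\[
\sigma=1,\qquad a'(u_c)=1 .
\]
We also modify $a$ outside a neighbourhood of the closure of the range of $\varphi$, so that $a',a'',\dots$ are bounded. We check in Section \ref{sec:univ} that the solution never sees this modification.

\begin{Thm}\label{thm:kato}
Problem \eqref{G} has a unique maximal solution with values in $H^\infty$, and it continues as long as $\av{u_x}_\infty$ is bounded. For every $k$,
\begin{equation}\label{tame}
\frac{d}{dt}\av{u_x}_{H^k}^2\leq C\av{u_x}_{H^k}^2,
\end{equation}
where $C$ depends only on $k$ and on upper bounds for $\av{u_x}_\infty$ and for the derivatives of $a$. If $t_0<t_c$, then $u\to u^0$ in $C([0,t_0],H^k)$ as $\la\to0$, for every $k$.
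\end{Thm}
\begin{proof}
This is the standard theory of \cite{Ka}, in the form used in \cite[Section 3]{MR}. The operator $M_\la(D)$ commutes with derivatives and with mollifiers, and $(M_\la(D)f,f)\geq0$. It is therefore absent from the energy estimates which give existence and uniqueness. In particular $\av u$ does not increase, and \eqref{tame} follows from one integration by parts and from \eqref{moser} applied to $u_x$.

As long as $\av{u_x}_\infty\leq1+\sup_{[0,t_0]}\av{u^0_x}_\infty$, all Sobolev norms of $u$ are bounded. The $L^2$ estimate for the difference gives $\av{u-u^0}\lesssim\sup_t\av{M_\la(D)u^0}\lesssim\la^{2\gamma}$. Interpolation and continuity in $t$ conclude the proof.
\end{proof}

We call $v\in\Z$ \emph{regular} if $v_x$ attains a negative minimum at a single point $x_*$, and $v_{xxx}(x_*)>0$. In this case we put
\begin{equation}\label{norm}
\tau=-\frac1{v_x(x_*)},\qquad v_*=v(x_*),\qquad P(y)=\tau^{-1/2}\bigl(v(x_*+\tau^{3/2}y)-v_*\bigr).
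\end{equation}
Thus $P(0)=P_{yy}(0)=0$ and $P_y\geq P_y(0)=-1$. When $v=a(u)$ we also put
\[
u_*=u(x_*),\qquad Q(y)=\tau^{-1/2}\bigl(u(x_*+\tau^{3/2}y)-u_*\bigr),
\]
so that $P_y=a'(u)Q_y$.

The \emph{cubic root profile} $V\in\Z$ is defined by $y=-V-V^3$. It satisfies
\begin{equation}\label{V}
-\tfrac12V+\bigl(\tfrac32y+V\bigr)V_y=0,\qquad |V_y|\leq|V/y|\leq\tfrac1{20}\quad\text{for }|y|\geq100 .
\end{equation}
We measure the distance from $V$ with the norm
\[
\av f_*=\sup_{y\neq0}\frac{|f(y)|}{w(y)},\qquad w(y)=\min\bigl(|y|^3,\,10^5|y|^{1/2}\bigr).
\]
The two expressions in $w$ agree at $|y|=100$. If $f=O(y^3)$ at the origin, then
\begin{equation}\label{star}
\av f_*\lesssim\av f_{C^3[-1,1]}+\av{\br y^{-1/2}f}_\infty .
\end{equation}

\begin{Rem}\label{rem:reg}
Suppose that $P\in\Z$ agrees with $V$ up to second order at $0$, and that $\av{P_y}_{H^4}\leq C$. If $\av{P_y-V_y}_\infty$ is small enough in terms of $C$, then $P_y-V_y$ is small in $W^{2,\infty}$ by interpolation. Hence $P$ is regular with minimum point $0$, and $P_{yyy}(0)$ is close to $V_{yyy}(0)=6$.
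\end{Rem}

\begin{Lem}\label{lem:hopf}
For $t<t_c$ the function $a(u^0)$ is regular, with $\tau=t_c-t$, $u_*=u_c$ and $x_*=x_c-v_c\tau$. As $\tau\to0$, the function $Q_y$ stays bounded in every $H^k$, and
\[
\av{P-V}_*+\av{Q_y-V_y}_{W^{1,\infty}}\to0 .
\]
\end{Lem}
\begin{proof}
Along the characteristic $x=z+tv_0(z)$ we have $u^0=\varphi(z)$ and $\pa_xa(u^0)=v_0'/J$, with $J=1+tv_0'(z)$. This proves the first statement.

Let $t\geq t_c/2$ and $d=\tau^{1/2}+\min(|z-z_c|,1)$. By genericity, $J$ is comparable to $d^2$, and $|\pa_z^iJ|\lesssim d^{2-i}$. Since $\pa_x=J^{-1}\pa_z$, induction gives
\[
|\pa_x^ju^0|\lesssim d^{1-3j}\sum_{i=1}^j|\varphi^{(i)}(z)| .
\]
Integrating against $dx=J\,dz$ we find $\av{\pa_x^ju^0}^2\lesssim\tau^{5/2-3j}$, that is, $\av{\pa_y^jQ}\lesssim1$. Moreover, $|x-x_*|$ is comparable to $|z-z_c|d^2$. This gives $|P|\lesssim|y|^{1/3}$ and $|Q_y|\lesssim\br y^{-2/3}+\tau$.

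Inverting $v_0$ near $z_c$ and using $\sigma=1$, we get $y=-P-P^3+\tau^{1/2}P^4\psi(\tau^{1/2}P)$ with $\psi$ smooth. So $P$ and $Q$ converge to $V$ in $C^\infty_{loc}$. Together with the bounds at infinity and interpolation, this proves the lemma.
\end{proof}

\section{Uniform estimates up to the critical scale}\label{sec:uniform}

The function $v=a(u)$ satisfies
\begin{equation}\label{v}
v_t+vv_x=g,\qquad g=-a'(u)M_\la(D)u .
\end{equation}
We first write an equation of this form in the variables \eqref{norm}. Put
\[
\Phi(y)=\tau^{1/2}g(x_*+\tau^{3/2}y),\qquad\nu=-\frac{\Phi_{yy}(0)}{P_{yyy}(0)},\qquad\mu=\frac1{1-\Phi_y(0)} .
\]

\begin{Lem}\label{lem:mod}
Let $v$ be a regular solution of $v_t+vv_x=g$, with $\Phi_y(0)<1$. Then
\begin{equation}\label{mod}
\dot\tau=-1/\mu,\qquad\dot v_*=\tau^{-1/2}(\Phi(0)-\nu),\qquad\dot x_*=v_*+\tau^{1/2}\nu .
\end{equation}
In the time variable $s=-\log\tau$, for which $dt=\mu\tau\,ds$,
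\begin{equation}\label{P}
P_s-\tfrac12P+\bigl(\tfrac32y+\mu P\bigr)P_y=\Psi:=\mu\bigl[\Phi-\Phi(0)+\nu(1+P_y)\bigr].
\end{equation}
\end{Lem}
\begin{proof}
Differentiating $v_{xx}(x_*,t)=0$ in time gives $(\dot x_*-v_*)v_{xxx}+g_{xx}=0$ at $x_*$. Next, $\dot v_*=g+(\dot x_*-v_*)v_x$, and the time derivative of $v_x(x_*,t)$ is $-v_x^2+g_x$. These three identities are \eqref{mod}. Substituting $v=v_*+\tau^{1/2}P$ in the equation gives \eqref{P}.
\end{proof}

\begin{Lem}\label{lem:transport}
Let $P^1,P^2$ satisfy $P^i(0,s)=0$, $P^i_y\geq-1$ and $\av{P^i_y-V_y}_\infty\leq1/20$, and let $|\mu(s)-1|\leq1/20$. If
\[
Y_s-\tfrac12Y+\bigl(\tfrac32y+\mu P^1\bigr)Y_y+\mu P^2_yY=F
\]
on $[s_0,s]$, then
\[
\av{Y(s)}_*\leq\exp\Bigl(4\int_{s_0}^s|\mu-1|\Bigr)\Bigl(\av{Y(s_0)}_*+\int_{s_0}^s\av F_*\Bigr).
\]
\end{Lem}
\begin{proof}
The field $\frac32y+\mu P^1$ is Lipschitz, vanishes at $0$, and points away from $0$. Along its characteristics, $Z=|Y|/w$ satisfies $Z'\leq-\Gamma Z+\av F_*$, where
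\[
\Gamma=\Bigl(\frac32+\mu\frac{P^1}y\Bigr)\frac{yw'}w+\mu P^2_y-\frac12 .
\]
For $|y|<100$ we have $yw'/w=3$, so $\Gamma\geq4(1-\mu)$. For $|y|>100$ we have $yw'/w=1/2$, while $|P^1/y|$ and $|P^2_y|$ are at most $1/10$ by \eqref{V}. So $\Gamma\geq\frac14-\frac3{20}\mu>0$.
\end{proof}

The size of the perturbation at the scale $\tau$ is
\[
\delta=(\la^2/\tau)^\gamma .
\]
The next theorem controls the solution as long as $\delta$ is small.

\begin{Thm}\label{thm:uniform}
There is a $K\geq1$ such that, for small $\la$, the solution of \eqref{G} exists on an interval $[0,t^\la]$ on which $a(u)$ is regular, $|\mu-1|\leq1/20$, and $\tau$ decreases from $t_c$ to $K\la^2$. On this interval, for every $k$,
\begin{equation}\label{bounds}
\av{Q_y}_{H^k}+\av{P_y}_{H^k}\leq C_k,\qquad\av\Phi_{W^{k,\infty}}+|\nu|+|\mu-1|\leq C_k\delta .
\end{equation}
Moreover, for every $\eta_1>0$ there are $\tau_1,K_1,\la_1>0$ such that
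\begin{equation}\label{close}
\av{P-V}_*+\av{P_y-V_y}_\infty+|u_*-u_c|\leq\eta_1
\end{equation}
whenever $\la\leq\la_1$ and $K_1\la^2\leq\tau\leq\tau_1$.
\end{Thm}
\begin{proof}
We have $\Phi=-a'(u)\,n(D)Q$, with $n(\xi)=\tau M_\la(\tau^{-3/2}\xi)$. By (M3), $|n(\xi)|\lesssim\delta(|\xi|^{\beta_1}+|\xi|^{\beta_2})$ for $\tau\geq\la^2$. In view of \eqref{mult}, all of \eqref{bounds} follows from the bounds on $Q_y$, provided that $P_{yyy}(0)$ stays away from $0$ and $\delta$ is small.

Let $t_0=t_c-\tau_0$, with $\tau_0$ small. On $[0,t_0]$, regularity and \eqref{bounds} follow, for small $\la$, from Theorem \ref{thm:kato} and Lemma \ref{lem:hopf}. Fix a small $\eta>0$, depending only on $a$, such that $a'\geq1/2$ on $[u_c-\eta,u_c+\eta]$. Let $[t_0,t^\la)$ be the largest interval on which the solution exists, $a(u)$ is regular, $\tau>K\la^2$, and
\begin{equation}\label{boot}
\begin{gathered}
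\av{Q_y-V_y}_{W^{1,\infty}}\leq\eta,\qquad|u_*-u_c|\leq\eta,\\
|\mu-1|\leq1/20,\qquad|P_{yyy}(0)-6|\leq1 .
\end{gathered}
\end{equation}
In this proof, $o(1)$ denotes a quantity which can be made arbitrarily small by taking $\tau_0$ small, $K$ large, and then $\la$ small. At $t=t_0$ all the quantities in \eqref{boot} are $o(1)$, and so is $\av{P-V}_*$. At the same time, each norm $\av{Q_y}_{H^k}$ is bounded independently of $\tau_0$ once $\la$ is small.

We have $|a'(u)-1|\lesssim\min(1,|u_*-u_c|+\tau^{1/2}|y|)$ and $|V_y|\lesssim\br y^{-2/3}$. Therefore
\begin{equation}\label{PQ}
\av{P_y-V_y}_\infty\lesssim\av{Q_y-V_y}_\infty+|u_*-u_c|+\tau^{1/3}.
\end{equation}
We choose $\eta$ and $\tau_0$ so small that the left side is at most $1/20$.

\emph{Sobolev estimates.} Let $E_j=\av{\pa_y^jQ}^2=\tau^{3j-5/2}\av{\pa_x^ju}^2$. Since $\mathrm{Re}\,M_\la\geq0$,
\[
\frac{dE_j}{ds}+\Bigl(3j-\frac52\Bigr)E_j\leq-2\mu\bigl(\pa_y^j(PQ_y),\pa_y^jQ\bigr).
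\]
For $j=1$ the right side equals $-\mu\int P_yQ_y^2$. It is at most $E_1/4+C$, because $|P_y|\leq1/10$ for $|y|\geq100$. Hence $E_1$ is bounded.

Let $j\geq6$. Since $P_y=a'(u)Q_y$,
\[
\pa^j(PQ_y)=P\,\pa^{j+1}Q+(j+1)P_y\,\pa^jQ+\mathcal R_j .
\]
Here $\mathcal R_j$ is a sum of products $\pa^{i_1}Q\cdots\pa^{i_l}Q$ with bounded coefficients, where $1\leq i_1,\dots,i_l\leq j-1$ and $i_1+\dots+i_l=j+1$. The functions $Q_y$ and $Q_{yy}$ are bounded by \eqref{boot}. Applying \eqref{moser} to $Q_{yy}$ we get $\av{\mathcal R_j}\lesssim\av{Q_y}_{H^{j-2}}$. By interpolation with $E_1$, the contribution of $\mathcal R_j$ is at most $E_j/2+C_j$. The first two terms contribute
\[
-\mu(2j+1)\int P_y(\pa^jQ)^2\leq\tfrac{21}{20}(2j+1)E_j .
\]
Hence $dE_j/ds\leq-E_j/2+C_j$. This proves \eqref{bounds} on $[t_0,t^\la)$. For each $k$, the constant is independent of $\tau_0$ and $K$ when $\la$ is small.

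\emph{Distance from $V$.} By \eqref{V} and \eqref{P}, the function $Y=P-V$ satisfies the equation of Lemma \ref{lem:transport}, with $P^1=P$, $P^2=V$ and
\[
F=\Psi-(\mu-1)VV_y .
\]
Since $Y=O(y^3)$ for all $s$, the equation shows that $F=O(y^3)$. By \eqref{star} and \eqref{bounds}, $\av F_*\lesssim\delta$. As $\int\delta\,ds\leq K^{-\gamma}/\gamma$, the lemma gives $\av{P-V}_*=o(1)$.

By \eqref{mod}, $|v_*-v_*(t_0)|\lesssim\tau_0^{1/2}$, so $u_*-u_c=o(1)$. By interpolation, $P_y-V_y$ and $Q_y-V_y$ are then $o(1)$ on each bounded set.

It remains to consider large $y$. Along the curves $dy/ds=\frac32y+\mu(P-\nu)$, which are the characteristics of \eqref{G}, the function $Q_y=\tau u_x$ satisfies
\[
\frac{d}{ds}Q_y=-(1+\mu P_y)Q_y+O(\delta).
\]
For $|y|\geq R\geq100$ we have $1+\mu P_y\geq1/2$. We follow the curve backwards until it meets $|y|=R$ or the initial time, and obtain $|Q_y|\leq|V_y(R)|+o(1)$ for $|y|\geq R$. Since $R$ is arbitrary, $\av{Q_y-V_y}_\infty=o(1)$.

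\emph{Conclusion.} By interpolation, \eqref{PQ}, \eqref{bounds} and Remark \ref{rem:reg}, all the quantities in \eqref{boot} are $o(1)$, and $a(u)$ is still regular at $t^\la$. The solution continues by Theorem \ref{thm:kato}. Hence $\tau(t^\la)=K\la^2$. The left side of \eqref{close} has been shown to be $o(1)$. So the last statement follows by repeating the argument with a smaller $\tau_0$ and a larger $K$.
\end{proof}

\section{Critical solutions of the model equation}\label{sec:critical}

By a \emph{solution} of \eqref{U} on an interval $I$ we mean a function $U\in C^1(I,C^k_{loc})$ with $U_X\in C(I,H^k)$, for every $k$, which satisfies the equation pointwise. Equation \eqref{U} is invariant under the \emph{symmetries}
\begin{equation}\label{sym}
U(X,T)\longmapsto c+U\bigl(X-X_0-c(T-T_0),\,T-T_0\bigr).
\end{equation}
For a regular $U(\cdot,T)$, we denote by $X_*,U_*,\tau,P$ the quantities \eqref{norm}.

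\begin{Def*}
A solution of \eqref{U} on a half-line $(-\infty,T_1)$ is \emph{critical} if it is regular for all sufficiently negative $T$ and, as $T\to-\infty$, the following hold: $\tau\to\infty$, $P_y$ is bounded in every $H^k$, and $\av{P-V}_*+\av{P_y-V_y}_\infty\to0$.
\end{Def*}

\begin{Lem}\label{lem:L2}
Let $U^1,U^2$ be solutions of \eqref{U}, and put $W=U^1-U^2$ and $A=\av{\br X^{-1/2}U^1}_\infty$. With $\omega$ and $k$ as in Lemma \ref{lem:kernel},
\[
\frac d{dT}\av{\omega W}\leq\Bigl(\av{U^1_X}_\infty+\av{U^2_X}_\infty+\frac{C(1+A)}{R^{1/2}}\Bigr)\av{\omega W}+\frac CR\av{W_X}_{H^k}.
\]
In particular, two solutions which agree at some time agree at all later times.
\end{Lem}
\begin{proof}
The function $Z=\omega W$ belongs to $H^\infty$ and satisfies
\[
Z_T+U^1Z_X+U^2_XZ+m(D)Z=U^1\frac{\omega'}\omega Z+[m(D),\omega]W .
\]
Take the scalar product with $Z$. Then use $\mathrm{Re}\,m\geq0$, the bound $|U^1\omega'/\omega|\lesssim AR^{-1/2}$, and \eqref{k2}. The last statement follows from Gronwall's lemma as $R\to\infty$.
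\end{proof}

Thus every critical solution has a unique maximal extension, to an interval $(-\infty,T_{\max})$. From now on we consider this extension.

\begin{Thm}\label{thm:unique}
Any two critical solutions of \eqref{U} are related by a symmetry.
\end{Thm}
\begin{proof}
We apply Lemma \ref{lem:mod} to the two solutions $U^1,U^2$, with $g=-m(D)U^i$. Here
\[
\Phi^i=-\delta\,m(D)P^i,\qquad\delta=\tau^{1-3\beta/2}=e^{(3\beta/2-1)s}.
\]
By \eqref{mult} and Remark \ref{rem:reg}, $\mu^i-1$ and $\nu^i$ are $O(\delta)$. So we can use $s\to-\infty$ as the time variable for both solutions.

The difference $Y=P^1-P^2$, taken at equal $s$, satisfies the equation of Lemma \ref{lem:transport} with $\mu=\mu^1$ and
\[
F=\Psi^1-\Psi^2-(\mu^1-\mu^2)P^2P^2_y .
\]
Let $\ell(s)=\sup_{s'\leq s}\av{Y(s')}_*$, which tends to $0$ as $s\to-\infty$. Fix $p\in(0,1)$. All derivatives of $Y$ of positive order are bounded. Interpolation on unit intervals, followed by \eqref{k1}, therefore gives for every $j$
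\[
|\pa^jY|+|\pa^jm(D)Y|\lesssim\ell^p\br y^{1/2}.
\]
Consequently $\mu^1-\mu^2$, $\nu^1-\nu^2$ and $\Phi^1(0)-\Phi^2(0)$ are $O(\delta\ell^p)$. As before $F=O(y^3)$, and $|P^2P^2_y|\lesssim\br y^{1/2}$. So \eqref{star} gives $\av F_*\lesssim\delta\ell^p$. Lemma \ref{lem:transport}, with $s_0\to-\infty$, yields $\ell\lesssim\delta\ell^p$. Since $p$ is arbitrary,
\[
\ell=O(\tau^{-N})\qquad\text{for every }N .
\]

We now return to the original variables. By \eqref{mod},
\[
\frac{dT}{ds}=\mu\tau,\qquad\frac{dU_*}{ds}=\mu\tau^{1/2}(\Phi(0)-\nu),\qquad\frac{dX_*}{ds}=\mu\tau(U_*+\tau^{1/2}\nu).
\]
Thus $|T|/\tau\to1$, $U_*=O(\tau^{1/2})$ and $X_*=O(\tau^{3/2})$ for each solution. The differences $T^1(s)-T^2(s)$ and $U^1_*(s)-U^2_*(s)$ have derivatives $O(\tau^{-N})$, so they have limits as $s\to-\infty$. After applying a symmetry to $U^2$, these limits vanish and the differences are $O(\tau^{-N})$. The same then holds for $X^1_*-X^2_*$, after a translation in $X$.

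For very negative $T$ we have
\[
|U^i|\lesssim|T|^{1/2}\br X^{1/2},\qquad|U^i_X|\leq3/|T|,\qquad|U^i_T|\lesssim\br X^{1/2}.
\]
It follows that $W=U^1-U^2$, now taken at equal $T$, satisfies $|W|\leq C_N|T|^{-N}\br X^{1/2}$ for every $N$.

Fix a very negative $T$, and apply Lemma \ref{lem:L2} on $[T_0,T]$ with $R=|T_0|^8$. The norm $\av{W_X}_{H^k}$ is bounded on $(-\infty,T]$, and $\av{\omega W(T_0)}\lesssim R|T_0|^{-N}$. Hence
\[
\av{\omega W(T)}\lesssim|T_0|^6\bigl(|T_0|^{8-N}+|T_0|^{-7}\bigr).
\]
Taking $N=15$ and letting $T_0\to-\infty$, we get $W(T)=0$. The two maximal solutions then coincide by Lemma \ref{lem:L2}.
\end{proof}

\section{Universality of the critical behaviour}\label{sec:univ}

Given a \emph{centre} $(x_\la,t_\la,u_\la)$, we define $U^\la$ by
\begin{equation}\label{zoom}
u\bigl(x_\la+a(u_\la)\la^2T+\la^3X,\ t_\la+\la^2T\bigr)=u_\la+\la\,U^\la(X,T).
\end{equation}
It satisfies
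\begin{equation}\label{Ul}
U^\la_T+b\,U^\la_X+m_\la(D)U^\la=0,\qquad b=\la^{-1}\bigl(a(u_\la+\la U^\la)-a(u_\la)\bigr).
\end{equation}
The derivatives of $b$ with respect to $U^\la$ are bounded uniformly in $\la$. So \eqref{tame} applies to $U^\la$ uniformly in $\la$.

\begin{Thm}\label{thm:main}
For every $\beta>2/3$, equation \eqref{U} has a critical solution. Let $U$ be one of them, let (M1)--(M3) hold, and let the catastrophe be generic and normalised as in Section \ref{sec:kato}. Then there are centres $(x_\la,t_\la,u_\la)\to(x_c,t_c,u_c)$ with the following property. For every compact interval $I\subset(-\infty,T_{\max})$ and small $\la$, the solution of \eqref{G} exists up to the time $t_\la+\la^2\max I$, and
\begin{equation}\label{conv}
\begin{aligned}
U^\la&\to U&&\text{locally uniformly on }\R\times I,\\
U^\la_X&\to U_X&&\text{in }C(I,H^k)\text{ for every }k .
\end{aligned}
\end{equation}
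\end{Thm}
\begin{proof}
Fix $\eta_1\leq1/20$ so small that Remark \ref{rem:reg} applies and $a'\geq1/2$ on $[u_c-\eta_1,u_c+\eta_1]$. Enlarge $K$ so that \eqref{close} holds with $K_1=K$. We first use the centre
\begin{equation}\label{centre}
t_\la=t^\la,\qquad x_\la=x_*(t^\la),\qquad u_\la=u_*(t^\la).
\end{equation}

\emph{Convergence of the centres.} Put
\[
\hat t=t+\tau-t_c,\qquad\hat v=v_*-v_c,\qquad\hat x=x_*-x_c-v_c(t-t_c)+\tau\hat v .
\]
These quantities vanish at $t=0$. By \eqref{mod} and \eqref{bounds},
\begin{equation}\label{drift}
\frac{d\hat t}{dt}=O(\delta),\qquad\frac{d\hat v}{dt}=O(\delta\tau^{-1/2}),\qquad\frac{d\hat x}{dt}=\tau g(x_*,t)+\hat v\,\frac{d\hat t}{dt},
\end{equation}
and $\tau g=O(\delta\tau^{1/2})$. Now $\delta\leq1$, and $\delta\to0$ for each fixed $\tau$. By dominated convergence in the variable $\tau$, the centres tend to $(x_c,t_c,u_c)$.

\emph{Compactness.} Let $T_1\geq0$. Suppose that, along a sequence $\la\to0$, the solutions $U^\la$ exist up to $T_1$, with $\av{U^\la_X}_\infty$ uniformly bounded on $[0,T_1]$. This is true for $T_1=0$. We claim that a subsequence converges in the sense of \eqref{conv}, on every compact $I\subset(-\infty,T_1]$, to a critical solution.

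For $T\leq0$ the normalised profile of $b$ is the function $P$ of Theorem \ref{thm:uniform}, with scale $\tau^\la=\tau/\la^2$. We have $\tau^\la(0)=K$ and $d\tau^\la/dT=-1/\mu$. By \eqref{bounds},
\begin{equation}\label{inner}
\av{\pa_X^jU^\la(T)}\leq C_j(K+|T|)^{5/4-3j/2},\qquad j\geq1,\quad T\leq0 .
\end{equation}
On $[0,T_1]$ these norms are bounded by \eqref{tame}. By \eqref{mult}, $m_\la(D)U^\la$ is bounded on compact time intervals. Since $U^\la(0,0)=0$, integration along the characteristic through the origin shows that $U^\la$ and $b$ are $O(\br X^{1/2})$ there.

By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly, with all its $X$-derivatives, to some function $U$. To prove the strong convergence of $W=U^\la_X$, we estimate its tails. Let $\chi=1-\psi(X/R)$, where $\psi\in C_c^\infty$, $0\leq\psi\leq1$, and $\psi=1$ on $[-1,1]$. From \eqref{Ul},
\[
\frac d{dT}\av{\chi W}\leq\frac12\sup_{|X|\geq R}|b_X|\,\av{\chi W}+\av{b\chi'W}+\av{[m_\la(D),\chi]W}.
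\]
Fix $T_0<0$. On $[T_0,T_1]$ the second term on the right is $O(R^{-1/2})$. For large $k$ we have $(m_\la-m)(D)\to0$ as an operator from $H^k$ to $L^2$, and $m$ is locally H\"older continuous of exponent $2/3$. So the third term is $O(R^{-2/3})+o(1)$ as $\la\to0$.

For large $R$ and $T\in[T_0,0]$, \eqref{close} and \eqref{V} give $|b_X|\leq1/(10\tau^\la)$ on $|X|\geq R$. Gronwall's lemma and \eqref{inner} then yield
\[
\limsup_{R\to\infty}\ \limsup_{\la\to0}\ \sup_{[T_0,T_1]}\av{\chi W}\lesssim|T_0|^{1/10}\,|T_0|^{-1/4}.
\]
Letting $T_0\to-\infty$, we see that $U^\la_X\to U_X$ in $C(I,L^2)$. Interpolation gives \eqref{conv}.

Since $a'(u_\la)\to1$, we have $b\to U$. By (M2) and (M3), $m_\la(D)U^\la\to m(D)U$. So $U$ solves \eqref{U}. The bounds \eqref{bounds} and \eqref{close} pass to the limit. With Remark \ref{rem:reg}, they show that $U$ is critical and is regular for all $T\leq0$. Moreover
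\begin{equation}\label{pin}
\tau\text{ is strictly decreasing on }(-\infty,0],\quad\tau(0)=K,\quad X_*(0)=U_*(0)=0 .
\end{equation}
This proves the claim. It also proves that critical solutions exist, as one can take $m_\la=m$.

\emph{Identification of the limit.} By Theorem \ref{thm:unique}, two such limits are related by a symmetry \eqref{sym}. The conditions on $\tau$ in \eqref{pin} force $T_0=0$, and the other two force $X_0=c=0$. Thus all the limits are restrictions of a single critical solution $U$.

\emph{Continuation.} By \eqref{tame}, a bound on $\av{U^\la_X}_{H^1}$ at one time gives existence, with uniform bounds, for a further time $h>0$ independent of $\la$. In particular $T_{\max}>0$.

Let $0<T_1<T_{\max}$ and $A=1+\sup_{[0,T_1]}\av{U_X}_\infty$. Suppose that, along a sequence $\la\to0$, the norm $\av{U^\la_X}_\infty$ first reaches $A$ at times $T^\la\in[0,T_1]$. We may assume that $T^\la\to T_2$. By \eqref{tame} the solutions are uniformly bounded on some interval $[0,T_2+h]$. The claim then gives $\av{U^\la_X(T^\la)}_\infty\to\av{U_X(T_2)}_\infty<A$, a contradiction. Hence the claim applies on $[0,T_1]$, and \eqref{conv} holds for the whole family.

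Any other critical solution is the image of $U$ under a symmetry. It is obtained by moving the centre by fixed amounts in the variables $X,T,U$.

Finally, along characteristics $u$ changes by at most $\int\av{M_\la(D)u}_\infty dt$. The integrand is $O(\delta\tau^{-1/2})$ up to $t^\la$, and $O(\la^{-1})$ during the remaining time, which is $O(\la^2)$. So the integral tends to $0$, and the modification of $a$ in Section \ref{sec:kato} has no effect.
\end{proof}

\begin{Rem}
If $U$ is critical for $m$ and $c>0$, then $cU(X/c^3,T/c^2)$ is critical for $c^{3\beta-2}m$. The classes are therefore labelled by $\beta$ and by the direction of $(\kappa,\theta)$. Different symbols $m,\tilde m$ have different critical solutions. Indeed, a common solution would satisfy $(m-\tilde m)\widehat{U_X}=0$, and $m-\tilde m$ has only finitely many zeros.
\end{Rem}

\section{Global existence of the universal solution}\label{sec:global}

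\begin{Thm}\label{thm:global}
We have $T_{\max}=+\infty$ in each of the following cases:
\begin{itemize}
\item[(i)] $\kappa>0$ and $\beta>3/2$;
\item[(ii)] $\theta=0$ and $1<\beta\leq3/2$;
\item[(iii)] $\kappa=0$ and $\beta\geq2$.
\end{itemize}
\end{Thm}
\begin{proof}
Take $a(u)=u$ and $m_\la=m$ in the previous section. Up to a Galilean transformation, $U^\la$ is then a solution of \eqref{U} with values in $H^\infty$. By the compactness claim, it is enough to prove the following for such solutions: for every $L>0$, the norm $\av{U_X}_\infty$ is bounded on $[0,L]$ in terms of $L$ and of the norms $\av{U_X(0)}_{H^k}$. The bound must not depend on $\av{U(0)}$.

Let $B$ be the solution of $B_T+BB_X=0$ whose datum is the part of $U(0)$ with frequencies $|\xi|\leq\rho$. We choose $\rho$ so that $\av{B_X(0)}_\infty\leq\rho^{1/2}\av{U_X(0)}\leq1/(2L)$. Then $B$ exists on $[0,L]$, and $B_X$ is bounded in every $H^k$. Since $\beta>1$, so is $r=-m(D)B$. The difference $Y=U-B$ is initially bounded in every $H^k$, and
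\begin{equation}\label{Y}
Y_T+YY_X+m(D)Y=r-(BY)_X .
\end{equation}
The right side contributes $O(1+\av Y_{H^j}^2)$ to $\frac d{dT}\av Y_{H^j}^2$, and only derivatives of $B$ enter this bound. In particular $\av Y$ is bounded. We need a bound on $\av Y_{H^2}$.

(i) By interpolation, the nonlinear term in the $H^2$ estimate is at most
\[
C\av{Y_X}_\infty\av Y_{H^2}^2\lesssim\av Y_{H^{2+\beta/2}}^{11/(4+\beta)} .
\]
The exponent is less than $2$, so this term is absorbed by the dissipation.

(ii) The maximum principle for $|D|^\beta$ bounds $\av Y_\infty$. The nonlinear term is at most $C\av{Y^2}_{H^{5/2}}\av Y_{H^{5/2}}\lesssim\av Y_{H^{5/2}}^2$. It is absorbed because $5/2<2+\beta/2$.

(iii) Put $\alpha=\beta-1\geq1$. The quantity
\[
\mathcal H=\int\Bigl(\frac\theta2\,Y|D|^\alpha Y+\frac16Y^3\Bigr)dX
\]
is conserved by the left side of \eqref{Y}. We have $\av Y_{L^3}^3\lesssim\av Y_{H^{1/2}}$ and $\int Y^2(BY)_X=\frac23\int B_XY^3$. Symmetrising in Fourier variables, and using
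\[
\bigl|\xi_1|\xi_1|^\alpha+\xi_2|\xi_2|^\alpha\bigr|\lesssim|\xi_1+\xi_2|\,(|\xi_1|+|\xi_2|)^\alpha,
\]
we also get $|(|D|^\alpha Y,(BY)_X)|\lesssim\av Y_{H^{\alpha/2}}^2$. Thus $|\mathcal H'|\lesssim1+|\mathcal H|$, and $\av Y_{H^{\alpha/2}}$ is bounded.

Fix an integer $j\geq\alpha+1$. Splitting frequencies at $1+\av Y_{H^j}^2$, as in \cite{BG}, we obtain
\begin{equation}\label{log}
\|\hat Y\|_{L^1}^2\lesssim\log(2+\av Y_{H^j}).
\end{equation}
Let $\Lambda_l(q)$ be the integral of $q\,\hat Y(\xi_1)\cdots\hat Y(\xi_l)$ over $\xi_1+\dots+\xi_l=0$, normalised so that $\Lambda_l(1)=\int Y^l$. On the plane $\xi_1+\xi_2+\xi_3=0$ put
\[
h_p=\sum_{i=1}^3\xi_i|\xi_i|^p,\qquad q=\frac{h_{2j}}{3\theta h_\alpha}.
\]
The function $q$ is symmetric, even, and homogeneous of degree $2j-\alpha$. At the point $(1,z,-1-z)$, with $0\leq z\leq1$, we have
\[
-\frac{h_p}z=\frac{(1+z)^{p+1}-1}z-z^p .
\]
For $p\geq1$ this function is positive and Lipschitz on $[0,1]$. Hence $q$ is locally Lipschitz, with $|q|\lesssim N^{2j-\alpha}$ and $|\nabla q|\lesssim N^{2j-\alpha-1}$, where $N=\max|\xi_i|$.

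The two largest frequencies are always comparable. So
\[
|\Lambda_3(q)|\lesssim\|\hat Y\|_{L^1}\av Y_{H^{j-\alpha/2}}^2 .
\]
By \eqref{log} and interpolation, for a large constant $C_0$ the quantity
\[
E=C_0+\av{\pa^jY}^2+\Lambda_3(q)
\]
is comparable to $1+\av Y_{H^j}^2$, and $E\geq2$.

We now compute $E'$. The nonlinearity contributes $\Lambda_3(ih_{2j}/3)$ to the derivative of $\av{\pa^jY}^2$. The dispersion contributes $\Lambda_3(-i\theta h_\alpha q)$ to the derivative of $\Lambda_3(q)$. These two terms cancel.

The nonlinearity acting on $\Lambda_3(q)$ gives a quartic form with symbol $O(N^{2j-\alpha+1})=O(\br N^{2j})$. This form is $O(\|\hat Y\|_{L^1}^2E)$. The term $r$ gives $O(E)$. The term $(BY)_X$ acting on $\Lambda_3(q)$ gives a form whose symbol is, up to a constant,
\[
\hat B(\eta)\sum_{i=1}^3(\xi_i+\eta)\,q(\xi+\eta e_i),\qquad\xi_1+\xi_2+\xi_3+\eta=0 ,
\]
where $e_1,e_2,e_3$ is the standard basis. Since $\sum_i(\xi_i+\eta)=2\eta$, the Lipschitz bound shows that this symbol is $O\bigl(|\widehat{B_X}(\eta)|(N+|\eta|)^{2j-\alpha}\bigr)$. The form is therefore $O(\|\hat Y\|_{L^1}E)$. Altogether $E'\lesssim E\log E$, and $E$ is bounded on $[0,L]$.
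\end{proof}

\begin{Rem}
We do not know whether $T_{\max}$ is finite in the remaining cases. For $\kappa=0$ and $\beta\leq3/2$, the numerical results of \cite{KS} on decaying solutions suggest that it may be.
\end{Rem}

\section{The position of the critical window}\label{sec:centre}

We finally compare the centres of Theorem \ref{thm:main} with the point of gradient catastrophe.

\begin{Thm}\label{thm:centre}
(i) If $\beta>5/3$, there is exactly one critical solution $U^\circ$ such that
\begin{equation}\label{circ}
T+\tau\to0,\qquad U_*\to0,\qquad X_*+\tau U_*\to0\qquad\text{as }T\to-\infty .
\end{equation}
If $\beta_1>5/3$, Theorem \ref{thm:main} holds for $U=U^\circ$ with the centre $(x_c,t_c,u_c)$.

(ii) Let $m_\la=m$ and $4/3<\beta<5/3$. The centres \eqref{centre} satisfy $t_\la-t_c=O(\la^2)$, $u_\la-u_c=O(\la)$ and
\[
x_\la-x_c-v_c(t_\la-t_c)=\la^{3\beta-2}\bigl(\Xi+o(1)\bigr),
\]
where
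\[
\Xi=-\int_0^{t_c}(t_c-t)\,\bigl(m(D)u^0\bigr)\bigl(x_c-v_c(t_c-t),t\bigr)\,dt .
\]
If $\Xi\neq0$ and \eqref{zoom} is centred at $(x_c,t_c,u_c)$, then $U^\la_X(\cdot,T)\to0$ locally uniformly for all sufficiently negative $T$. Every compactly supported generic datum has $\Xi\neq0$, possibly after an arbitrarily small perturbation.
\end{Thm}
\begin{proof}
(i) If $\beta_1>5/3$ then $\gamma>3/2$. Integrating \eqref{drift} from $t=0$, we get
\begin{equation}\label{hat}
\hat t=O(\delta\tau),\qquad\hat v=O(\delta\tau^{1/2}),\qquad\hat x=O(\delta\tau^{3/2}).
\end{equation}
At $\tau=K\la^2$ this shows that the centre \eqref{centre} lies at a bounded distance from $(x_c,t_c,u_c)$ in the variables $X,T,U$. By Theorem \ref{thm:main}, the functions \eqref{zoom} centred at $(x_c,t_c,u_c)$ converge along subsequences to critical solutions.

By \eqref{hat}, for any such limit the three quantities in \eqref{circ} are $O(\tau^{1-\gamma})$, $O(\tau^{1/2-\gamma})$ and $O(\tau^{3/2-\gamma})$ respectively. So \eqref{circ} holds. A symmetry \eqref{sym} changes the three limits in \eqref{circ} into $T_0$, $c$ and $X_0$. By Theorem \ref{thm:unique}, the limit is therefore unique. The existence of $U^\circ$ for every $\beta>5/3$ follows by taking $m_\la=m$.

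(ii) Here $\beta_1=\beta$, so $1<\gamma<3/2$ and $M_\la=\la^{2\gamma}m$, with $2\gamma=3\beta-2<3$. The first two estimates in \eqref{hat} still hold. They give the bounds on $t_\la$ and $u_\la$, and they show that the term $\hat v\,d\hat t/dt$ in \eqref{drift} has integral $O(\la^3)$.

The remaining term satisfies $\la^{-2\gamma}\tau|g(x_*,t)|\lesssim\tau^{1/2-\gamma}$, which is integrable. By Theorem \ref{thm:kato} and dominated convergence in the variable $\tau$, we get $\la^{-2\gamma}\hat x(t^\la)\to\Xi$. Since $\tau\hat v=O(\la^3)$ at $t^\la$, this is the stated formula.

If $\Xi\neq0$, the point $(x_c,t_c)$ has bounded $T$ and $|X|\to\infty$ in the coordinates attached to \eqref{centre}. The convergence $U^\la_X\to0$ then follows from \eqref{conv}.

Away from the origin, the kernel of $m(D)$ equals $c_\pm|x|^{-1-\beta}$ for $\pm x>0$. The constants $c_\pm$ are not both zero, because $m$ is not a polynomial. Let $\varphi$ have compact support. Add to it a small nonnegative bump, far from the support, on a side from which the kernel acts nontrivially. On $[0,t_c]$ the new solution of \eqref{H} is the sum of two solutions with disjoint supports, and it has the same catastrophe. The bump adds to the integrand of $\Xi$ a nonzero term of constant sign. So $\Xi\neq0$ for at least one of the two data.
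\end{proof}

\begin{Rem}
When $\beta>5/3$, part (i) shows that computing the limit for one equation and one datum identifies $U^\circ$ for the whole class. For example, the profile found in \cite{BMM} for the Benjamin--Ono equation with rational data also describes, for all $T$, the generic catastrophe of the Benjamin equation and of the Benjamin--Ono equation with an arbitrary nonlinearity $a(u)$.
\end{Rem}

\end{document}
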